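\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\grSpec}{grSpec}
\DeclareMathOperator{\grdim}{grdim}
\DeclareMathOperator{\grht}{grht}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{Classical Krull dimension of polynomial and graded rings}
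\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classical Krull dimension of the polynomial ring $R[x]$ over an arbitrary right Noetherian ring $R$ is shown to exceed that of $R$ by exactly one, which settles a test problem of Goodearl and Warfield. Infinite ordinal dimensions are allowed, and the heights of all prime ideals of $R[x]$ are computed. These statements are deduced from a dimension inequality for filtered rings and a height formula for $\ZZ^n$-graded rings. For a ring strongly graded by a polycyclic-by-finite group $G$, with right Noetherian identity component $R$, the dimension is bounded by the sum of the $G$-prime length of $R$ and the plinth length of $G$. The bound is attained by every group ring $R[G]$.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the length of chains of prime ideals in non-commutative Noetherian rings. It is measured by the {\em classical Krull dimension}, also called the {\em prime length}, which we denote by $\dim$ (see Section~\ref{sec.pre.dim}). By a theorem of Krull, every commutative Noetherian ring $R$ satisfies
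\begin{equation}\label{krull}
\dim R[x] = \dim R+1.
\end{equation}
Whether \eqref{krull} holds without commutativity is one of the test problems for Noetherian rings collected by Goodearl and Warfield \cite[Appendix]{GooWar}, and to the best of our knowledge it has remained open. The corresponding formula for the Gabriel-Rentschler Krull dimension is classical \cite[Section~6.5]{McCRob}. It implies \eqref{krull} whenever the two dimensions of $R$ agree, for instance if $R$ is fully bounded. In general they differ, as the Weyl algebra shows. The usual commutative proof of \eqref{krull} relies on localization and systems of parameters, and neither is available in a general Noetherian ring. Counting the members of a chain which lie over a fixed prime of $R$, as in Seidenberg's work \cite{Sei1}, gives only $\dim R[x]\leq 2\dim R+1$ when $\dim R$ is finite.

We prove that \eqref{krull} holds for every right Noetherian ring, of finite or infinite dimension, and that $P[x]$ has the same height as $P$ for every prime ideal $P$ of $R$ (see Theorem~\ref{thm.main}). The method is to apply Jategaonkar's principal ideal theorem \cite{Jat} to a Rees ring. This degenerates a chain of primes into a chain of {\em graded} primes of the same length (see Lemma~\ref{lem.degen} and Proposition~\ref{prop.filt}). It also shows that an Ore extension $R[x;\sigma,\delta]$ raises the dimension by at most one (see Corollary~\ref{cor.ore}). For a $\ZZ^n$-graded right Noetherian ring we find that the height of a graded prime can be computed with graded primes alone, and we express the height of an arbitrary prime through that of its graded part (see Theorem~\ref{thm.graded}). In the commutative case this is due to Matijevic and Roberts \cite{MatRob} and to Goto and Watanabe \cite{GotWat}. In the non-commutative case the primes with a fixed graded part are described by the stratification theory of \cite{GooLet}, \cite{Lor}, while Theorem~\ref{thm.graded} controls chains which pass through several strata.

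We then consider a ring $S$ strongly graded by a polycyclic-by-finite group $G$, whose identity component $R$ is right Noetherian. Roseblade \cite[Theorem~H1]{Ros} proved that the dimension of the group algebra of $G$ over a field is the {\em plinth length} $p(G)$. Passman \cite{Pas} described the primes of a crossed product $R*G$ which have a given intersection with $R$, and Chin and Quinn \cite{ChiQui} bounded the chains of primes without homogeneous elements when the grading group is nilpotent-by-finite. These results concern a single fibre of the contraction map, so the estimates for $\dim S$ which they yield are multiplicative, like Seidenberg's. We obtain the additive estimate
$$
\dim_G R\leq \dim S\leq \dim_G R+p(G),
$$
where $\dim_G R$ is the $G$-prime length of $R$. We also show that $\dim R[G]=\dim R+p(G)$, which extends Roseblade's formula from fields to all right Noetherian rings (see Theorem~\ref{thm.poly}).

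An appendix contains a direct proof of a known incomparability property of $\ZZ$-graded rings, which is needed for Theorem~\ref{thm.graded}.

\section{Preliminaries}\label{sec.pre}
\subsection{Conventions and standard facts.}\label{sec.pre.not}
Rings are associative and unital, and they are non-zero whenever their dimension is mentioned. Ideals are two-sided. An element $u$ of a ring $A$ is {\em normal} if $uA=Au$. We use the following properties of a right Noetherian ring $A$; see \cite[Chapters~2 and~4]{McCRob}.
\begin{itemize}
\item[(N1)] There are finitely many primes minimal over a proper ideal $I$. Some product of them, with repetitions, lies in $I$, and every prime containing $I$ contains one of them.
\item[(N2)] If $A$ is semiprime, then it has a semisimple right ring of fractions $\Frac A$, and an ideal contained in no minimal prime contains a regular element.
\item[(N3)] An element with zero right annihilator is regular modulo the prime radical, so it lies in no minimal prime.
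\item[(N4)] A prime minimal over $uA$, where $u$ is normal, has height at most one.
\end{itemize}
Property (N4) is Jategaonkar's principal ideal theorem \cite{Jat}, \cite[Theorem~4.1.11]{McCRob}.

\subsection{Ranks, heights and the classical Krull dimension.}\label{sec.pre.dim}
Let $X$ be a non-empty partially ordered set with the ascending chain condition. The {\em rank} of $P\in X$ and the {\em dimension} of $X$ are the ordinals
$$
\rk_X P=\sup\{\rk_X P'+1 \mid P'>P\},\qquad \dim X=\sup\{\rk_X P\mid P\in X\}.
$$
By Noetherian induction, $\rk_X\leq f$ for every strictly decreasing ordinal-valued function $f$ on $X$. All our upper bounds on dimensions come from this observation. The {\em height} $\hgt_X P\in\NN\cup\{\infty\}$ is the supremum of the lengths of finite chains in $X$ with largest element $P$. The classical Krull dimension of a right Noetherian ring $A$ is $\dim A=\dim\Spec A$, where $\Spec A$ is ordered by inclusion. The subscript $X$ is omitted if $X=\Spec A$.

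For ideals $I$, $J$ of $A$ we write $I\prec J$ if $I\subseteq J$ and no prime minimal over $I$ contains $J$. In this case every prime containing $J$ properly contains a prime minimal over $I$. Let $X\subseteq \Spec A$. If $I$ is a proper ideal and all the primes minimal over $I$ belong to $X$, let $d_X(I)$ be the largest of their ranks in $X$. Whenever both sides are defined,
\begin{equation}\label{drop}
I\prec J\quad\Longrightarrow\quad d_X(I)>d_X(J).
\end{equation}
For $X=\Spec A$ we have $d_X(I)=\dim A/I$.

\subsection{Graded and filtered rings.}\label{sec.pre.gr}
For an ideal $I$ of a $\ZZ^n$-graded ring $A$, let $I^*$ be the largest graded ideal contained in $I$. Since $\ZZ^n$ is an orderable group, $Q^*$ is prime whenever $Q$ is. In particular, the primes minimal over a graded ideal are graded. We write $\grSpec A$ for the set of graded prime ideals, $\grdim A$ for its dimension and $\grht$ for the height in it.

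A {\em filtration} of a ring $S$ is an ascending chain of additive subgroups $F_m$, $m\in\ZZ$, with union $S$, such that $1\in F_0$ and $F_lF_m\subseteq F_{l+m}$. It is {\em positive} if $F_{-1}=0$. The {\em Rees ring} is
$$
\widetilde S=\bigoplus_{m\in\ZZ}F_mt^m\subseteq S[t,t^{-1}],
$$
where $t$ is a central variable, and $\gr S=\widetilde S/t\widetilde S$. For an ideal $I$ of $S$, set $\widetilde I=\widetilde S\cap I[t,t^{-1}]$. The image of $\widetilde I$ in $\gr S$ is the graded ideal $\gr I$. The Rees ring is right Noetherian in each of the following cases.
\begin{itemize}
\item[(R1)] The filtration is positive and $\gr S$ is right Noetherian. Indeed, the subgroups $\bigoplus_m F_{\min(l,m)}t^m$, $l\geq 0$, form a positive filtration of $\widetilde S$ with associated graded ring $(\gr S)[t]$. Thus $S$ and $\widetilde S$ are right Noetherian by \cite[Theorem~1.6.9]{McCRob}.
\item[(R2)] The ring $S=\bigoplus_i S_i$ is $\ZZ$-graded and right Noetherian, and $F_m=\bigoplus_{i\leq m}S_i$. Here the rule $st^m\mapsto st^{m-i}$, for $s\in S_i$, defines an isomorphism $\widetilde S\cong S[t]$.
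\end{itemize}
In case (R2) we identify $\gr S$ with $S$ and write $\ini(I)$ for $\gr I$. This ideal is spanned by the top components of the elements of $I$, and it equals $I$ if $I$ is graded.

\subsection{Strongly graded rings and polycyclic groups.}\label{sec.pre.strong}
A ring $S=\bigoplus_{g\in G}S_g$ is {\em strongly graded} by a group $G$ if $S_gS_h=S_{gh}$ for all $g,h\in G$. Group rings and crossed products are examples. We denote the identity component by $R$ and assume that it is right Noetherian. Each $S_g$ is an invertible $R$-bimodule, so it is finitely generated on either side. If $G$ is polycyclic-by-finite, then $S$ is right Noetherian \cite{Bel}, \cite{ChiQui}.

For a normal subgroup $N$ of $G$, the ring $S$ is strongly $G/N$-graded with identity component $S_N=\bigoplus_{g\in N}S_g$. The formula
\begin{equation}\label{action}
{}^gI=S_gIS_{g^{-1}}
\end{equation}
defines an action of $G$ on the ideals of $S_N$. It preserves inclusions and products, and hence primeness, and $N$ acts trivially. The maps $J\mapsto J\cap R$ and $I\mapsto IS=SI$ are mutually inverse bijections between the graded ideals of $S$ and the $G$-stable ideals of $R$.

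A proper $G$-stable ideal $I$ of $R$ is {\em $G$-prime} if it contains a product of two $G$-stable ideals only when it contains one of the factors. Examples are $Q\cap R$, for a prime $Q$ of $S$, and the intersection of an orbit of primes of $R$. If $I$ is $G$-prime, then grouping the primes minimal over $I$ into orbits and using (N1) shows that they form a single finite orbit, with intersection $I$. In particular $R/I$ is semiprime. A $G$-stable ideal contained in one member of this orbit is contained in all of them, so
\begin{equation}\label{gprime}
I \mbox{ is $G$-prime, } J\supsetneq I \mbox{ is $G$-stable}\quad\Longrightarrow\quad I\prec J.
\end{equation}
The {\em $G$-prime length} $\dim_G R$ is the dimension of the set of $G$-prime ideals. It equals the dimension of the set $X$ of primes of $R$ with finite $G$-orbit. Indeed, $d_X$ is strictly decreasing on $G$-primes by \eqref{drop} and \eqref{gprime}. Conversely, $P\mapsto\bigcap_g{}^gP$ is strictly increasing on $X$, since every $P\in X$ is minimal over $\bigcap_g{}^gP$. In particular, $\dim_G R\leq\dim R$.

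A {\em plinth} for a group $H$ is a free Abelian group $\Lambda$ of finite positive rank with an action of $H$, such that $\Lambda\otimes\QQ$ is irreducible under every subgroup of finite index in $H$. Every polycyclic-by-finite group $G$ has a normal subgroup $H$ of finite index with a series
\begin{equation}\label{plinth}
1=H_0\subset H_1\subset\dots\subset H_p=H
\end{equation}
of normal subgroups of $H$, in which each $H_i/H_{i-1}$ is a plinth for $H$ under conjugation \cite{Ros}. The number $p=p(G)$ depends only on $G$ and is called its {\em plinth length}. It does not exceed the Hirsch length of $G$.

\section{Chains of primes in filtered and graded rings}\label{sec.main}
In this section we compare arbitrary chains of primes with chains of graded primes. The following notion describes when the first can be longer than the second by at most one step.

\begin{definition}\label{def.tight}
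Let $X$ be a non-empty partially ordered set with the ascending chain condition, and let $Y\subseteq X$. A {\em tight retraction} of $X$ onto $Y$ is an order-preserving map $X\to Y$, $Q\mapsto Q^\circ$, which is the identity on $Y$, satisfies $Q^\circ\leq Q$, and has the following properties whenever $Q<Q'$ and $Q\notin Y$:
\begin{itemize}
\item[(a)] $Q^\circ<(Q')^\circ$;
\item[(b)] if $Q'\in Y$, then $Q^\circ<M<Q'$ for some $M\in Y$.
\end{itemize}
\end{definition}

Condition (a) alone leads to bounds of Seidenberg's type. It is condition (b) which makes them additive.

\begin{lemma}\label{lem.tight}
Let $Q\mapsto Q^\circ$ be a tight retraction of $X$ onto $Y$. Set $\epsilon(Q)=0$ if $Q\in Y$ and $\epsilon(Q)=1$ otherwise. Then
$$
\dim X\leq\dim Y+1,\qquad \hgt_XQ=\hgt_YQ^\circ+\epsilon(Q)\quad\mbox{for all } Q\in X.
$$
\end{lemma}
\begin{proof}
Define
$$
\varphi(Q)=\rk_YQ^\circ+(1-\epsilon(Q)),\qquad \psi(Q)=\hgt_YQ^\circ+\epsilon(Q).
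$$
If $Q<Q'$, then $Y$ contains a chain from $Q^\circ$ to $(Q')^\circ$ of length at least $1+\epsilon(Q)-\epsilon(Q')$. This is clear if $Q\in Y$. If $Q\notin Y$, it is condition (a) when $Q'\notin Y$ and condition (b) when $Q'\in Y$. Consequently $\varphi(Q)>\varphi(Q')$ and $\psi(Q')\geq\psi(Q)+1$. Hence $\rk_X\leq\varphi\leq\dim Y+1$ and $\hgt_X\leq\psi$. The inequality $\hgt_X\geq\psi$ is obvious.
\end{proof}

Condition (b) will always be obtained from the next lemma.

\begin{lemma}\label{lem.degen}
Let $S$ be a filtered ring whose Rees ring is right Noetherian. If $P\subsetneq P'$ are prime ideals of $S$, then $\gr P\prec\gr P'$.
\end{lemma}
\begin{proof}
The ring $S[t,t^{-1}]$ is the localization of $\widetilde S$ at the powers of the central element $t$, and the ideals $P[t,t^{-1}]\subsetneq P'[t,t^{-1}]$ are prime. Their contractions $\widetilde P\subsetneq\widetilde{P'}$ are therefore primes of $\widetilde S$ which do not contain $t$. Suppose that a prime minimal over $\gr P$ contains $\gr P'$, and let $M$ be its preimage in $\widetilde S$. Then $M$ is minimal over $\widetilde P+t\widetilde S$, and
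$$
\widetilde P\subsetneq\widetilde{P'}\subsetneq M,
$$
because $t\in M$. This contradicts (N4) for the image of $t$ in $\widetilde S/\widetilde P$.
\end{proof}

\begin{proposition}\label{prop.filt}
If $S$ has a positive filtration such that $\gr S$ is right Noetherian, then
$$
\dim S\leq\grdim\gr S.
$$
In particular, $\dim A=\grdim A$ for every $\NN$-graded right Noetherian ring $A$.
\end{proposition}
\begin{proof}
Let $Y=\grSpec\gr S$. For a prime $P$ of $S$, the degree-zero component of $\gr P$ is $P\cap F_0$, which does not contain $1$. So $\gr P$ is a proper graded ideal and $d_Y(\gr P)$ is defined. By (R1), Lemma~\ref{lem.degen} and \eqref{drop}, the function $P\mapsto d_Y(\gr P)$ is strictly decreasing. Hence $\rk P\leq d_Y(\gr P)\leq\dim Y$. For the last assertion, filter $A$ by degree, so that $\gr A\cong A$, and note that $\grdim A\leq\dim A$.
\end{proof}

\begin{theorem}\label{thm.graded}
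Let $S$ be a $\ZZ^n$-graded right Noetherian ring.
\begin{enumerate}
\item $\grdim S\leq\dim S\leq\grdim S+n$.
\item For every prime $Q$ of $S$, we have $\hgt(Q/Q^*)\leq n$ and
$$
\hgt Q=\grht Q^*+\hgt(Q/Q^*).
$$
In particular, $\hgt P=\grht P$ for every graded prime $P$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $X_i$ be the set of primes which are graded for the $\ZZ^i$-grading given by the first $i$ coordinates. Thus $X_0=\Spec S$ and $X_n=\grSpec S$. Fix $i<n$ and consider the $\ZZ$-grading given by coordinate number $i+1$. For $Q\in X_i$, let $Q^\circ$ be the largest ideal in $Q$ which is graded for this $\ZZ$-grading, and form $\ini(Q)$ with respect to it. Since $Q$ contains the $\ZZ^i$-components of each of its elements, both $Q^\circ$ and $\ini(Q)$ are $\ZZ^{i+1}$-graded.

We claim that $Q\mapsto Q^\circ$ is a tight retraction of $X_i$ onto $X_{i+1}$. Condition (a) is Lemma~\ref{lem.inc}. To verify (b), take $Q\in X_i\setminus X_{i+1}$ and $Q'\in X_{i+1}$ with $Q\subsetneq Q'$. By (R2) and Lemma~\ref{lem.degen},
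$$
\ini(Q)\prec\ini(Q')=Q'.
$$
Thus $Q'$ properly contains a prime $M$ minimal over $\ini(Q)$, and $M\in X_{i+1}$. Take an element of $Q\setminus Q^\circ$ and delete those of its components which lie in $Q^\circ$. The top component of the result belongs to $\ini(Q)\setminus Q^\circ$. Hence $Q^\circ\subsetneq\ini(Q)\subseteq M\subsetneq Q'$, which proves the claim.

Now (1) follows from $n$ applications of Lemma~\ref{lem.tight}. For a prime $Q$, let $Q=Q_0\supseteq Q_1\supseteq\dots\supseteq Q_n=Q^*$ be its successive retractions, and let $e$ be the number of strict inclusions in this sequence. The same lemma gives $\hgt Q=\grht Q^*+e$. Applied to the prime $Q/Q^*$ of $S/Q^*$, this formula reads $\hgt(Q/Q^*)=e$, and (2) follows.
\end{proof}

We can now answer the question stated in the Introduction.

\begin{theorem}\label{thm.main}
Let $R$ be a right Noetherian ring and let $S=R[x_1,\dots,x_n]$ be the polynomial ring in $n$ central variables.
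\begin{enumerate}
\item $\dim S=\dim R+n$.
\item If $Q$ is a prime of $S$ and $P=Q\cap R$, then
$$
\hgt Q=\hgt P+\hgt(Q/PS).
$$
In particular, $\hgt PS=\hgt P$ for every prime $P$ of $R$.
\end{enumerate}
\end{theorem}
\begin{proof}
Consider first $R[x]$, graded by the degree in $x$. Let $M$ be a graded prime and let $P=M\cap R$, which is a prime of $R$. If $x\in M$, then $M=P+xR[x]$. Otherwise $ax^k\in M$ implies $a\in M$, and $M=P[x]$. Conversely, the ideals $P[x]$ and $P+xR[x]$ are prime for every prime $P$ of $R$. So $\grSpec R[x]$ is isomorphic to the product of $\Spec R$ and a two-element chain. In this set,
\begin{equation}\label{product}
\begin{aligned}
P[x]&\mbox{ has rank } \rk P+1 \mbox{ and height } \hgt P,\\
P+xR[x]&\mbox{ has rank } \rk P \mbox{ and height } \hgt P+1.
\end{aligned}
\end{equation}

(1) By Proposition~\ref{prop.filt} and \eqref{product}, $\dim R[x]=\grdim R[x]=\dim R+1$. The general case follows by induction on $n$.

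(2) Let $Q$ be a prime of $R[x]$ and $P=Q\cap R$. If $Q$ is not graded, then $x\notin Q$, so $Q^*=P[x]$. Theorem~\ref{thm.graded}(2) and \eqref{product} now show that $\hgt Q=\hgt P$ if $Q=P[x]$, and that $\hgt Q=\hgt P+1$ in every other case. For general $n$, set $Q_i=Q\cap R[x_1,\dots,x_i]$ and let $e$ be the number of indices $i\geq 1$ with $Q_i\neq Q_{i-1}[x_i]$. Then $\hgt Q=\hgt P+e$. The same formula over $R/P$ gives $\hgt(Q/PS)=e$.
\end{proof}

The upper bound survives when the variables are no longer central.

\begin{corollary}\label{cor.ore}
Let $S$ have a positive filtration with $F_0=R$, such that $\gr S$ is right Noetherian. Suppose that the positive part of $\gr S$ is generated, as an ideal, by homogeneous elements $u_1,\dots,u_n$ of positive degree, each normal modulo the ideal generated by its predecessors. Then $\dim S\leq\dim R+n$. In particular, for every right Noetherian ring $R$, automorphism $\sigma$ and $\sigma$-derivation $\delta$,
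$$
\dim R[x;\sigma,\delta]\leq\dim R+1.
$$
\end{corollary}
\begin{proof}
Let $A$ be an $\NN$-graded right Noetherian ring, and let $u\in A$ be a homogeneous normal element of positive degree. We show that
\begin{equation}\label{normal}
\grdim A\leq\grdim (A/uA)+1.
\end{equation}
Put $Y=\grSpec A$. For $M\in Y$, the graded ideal $M+uA$ has the same degree-zero component as $M$, so it is proper. Define
$$
f(M)=\begin{cases} d_Y(M+uA)+1 & \mbox{if $u\notin M$},\\ d_Y(M) & \mbox{if $u\in M$}.\end{cases}
$$
Let $M\subsetneq M'$ in $Y$. If $u\in M'$, then clearly $f(M)>f(M')$. If $u\notin M'$, then every prime containing $M'+uA$ has height at least two modulo $M$. Therefore $M+uA\prec M'+uA$ by (N4), and $f(M)>f(M')$ by \eqref{drop}. As $f\leq\grdim (A/uA)+1$, this proves \eqref{normal}.

The first assertion follows from Proposition~\ref{prop.filt} and $n$ applications of \eqref{normal}. For the second, filter $R[x;\sigma,\delta]$ by the degree in $x$. The associated graded ring is the right Noetherian ring $R[x;\sigma]$, in which $x$ is normal.
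\end{proof}

\begin{example}\label{ex.weyl}
Let $R$ be a right Noetherian algebra over a field. A crossed product $R*U(\mathfrak g)$ by a Lie algebra of finite dimension $n$ has associated graded ring $R[x_1,\dots,x_n]$, so its dimension is at most $\dim R+n$.

Next, let $R$ be any right Noetherian ring, $\sigma$ an automorphism of $R$ and $a$ a central element. The {\em generalized Weyl algebra} $S=R(\sigma,a)$ of \cite{Bav} is generated over $R$ by $x,y$, with
$$
yx=a,\qquad xy=\sigma(a),\qquad xr=\sigma(r)x,\qquad yr=\sigma^{-1}(r)y\qquad (r\in R).
$$
Filter $S$ by giving $R$ degree zero and $x,y$ degree one. Then $\gr S$ is a factor ring of $R[x;\sigma][y;\sigma^{-1}]$, where $\sigma$ fixes $x$. The images of $x$ and $y$ are normal and have zero product, so every prime of $\gr S$ contains one of them. Applying \eqref{normal} to $\gr S/(x)$ and to $\gr S/(y)$, we obtain $\dim S\leq\grdim\gr S\leq\dim R+1$.
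\end{example}

\begin{remark}\label{rem.sharp}
The Noetherian hypothesis in Theorem~\ref{thm.main} cannot be dropped, even for commutative rings \cite{Sei2}. The inequalities in Proposition~\ref{prop.filt} and Corollary~\ref{cor.ore} can be strict, since the first Weyl algebra in characteristic zero is simple.
\end{remark}

We turn to gradings by groups which need not be Abelian.

\begin{theorem}\label{thm.poly}
Let $G$ be a polycyclic-by-finite group and $R$ a right Noetherian ring.
\begin{enumerate}
\item If $S$ is a strongly $G$-graded ring with identity component $R$, then
$$
\dim_GR\leq\dim S\leq\dim_GR+p(G).
$$
\item The group ring satisfies $\dim R[G]=\dim R+p(G)$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem.rank}
Let $A$ be a right Noetherian ring, strongly graded by a group, with right Noetherian identity component $B$. Let $Q$ be a prime of $A$ and set $\overline B=B/(Q\cap B)$. If the right $\Frac\overline B$-module $(A/Q)\otimes_{\overline B}\Frac\overline B$ has finite length, then $Q'\cap B\supsetneq Q\cap B$ for every ideal $Q'\supsetneq Q$.
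\end{lemma}
\begin{proof}
The ring $\overline B$ is semiprime by Section~\ref{sec.pre.strong}, so the functor $-\otimes_{\overline B}\Frac\overline B$ is defined and exact. By (N2), the ideal $Q'/Q$ of $T=A/Q$ contains a regular element $y$. The right $\overline B$-modules $yT$ and $T$ are isomorphic, so their localizations have the same finite length. Hence $T/yT$ localizes to zero. In particular, the class of $1$ is annihilated by a regular element of $\overline B$, and this element lies in $yT\subseteq Q'/Q$.
\end{proof}

\begin{lemma}\label{lem.plinth}
Let $S$ be strongly graded by a polycyclic-by-finite group $H$, with right Noetherian identity component. For a normal subgroup $N$ of $H$, let $X(N)$ be the set of primes of $S_N$ which have finite $H$-orbit under \eqref{action}. If $K\subset N$ are normal subgroups of $H$ and $N/K$ is a plinth for $H$, then
$$
\dim X(N)\leq\dim X(K)+1.
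$$
\end{lemma}
\begin{proof}
Write $\Lambda=N/K$ additively. The ring $A=S_N$ is strongly $\Lambda$-graded with $A_0=B=S_K$, and both $A$ and $B$ are right Noetherian. For $g\in H$ and $\lambda\in\Lambda$,
\begin{equation}\label{conj}
S_gA_\lambda S_{g^{-1}}=A_{g\lambda}.
\end{equation}
So the action of $H$ preserves the graded ideals of $A$ and commutes with $Q\mapsto Q^*$. Let $Y$ be the set of graded members of $X(N)$. For $M\in Y$, the ideal $M\cap B$ is $\Lambda$-prime, has finite $H$-orbit and determines $M$. The primes minimal over it lie in $X(K)$. By \eqref{gprime} and \eqref{drop}, the function $M\mapsto d_{X(K)}(M\cap B)$ is strictly decreasing, so $\dim Y\leq\dim X(K)$. In view of Lemma~\ref{lem.tight}, it remains to prove that $Q\mapsto Q^*$ is a tight retraction of $X(N)$ onto $Y$.

Fix $Q\in X(N)\setminus Y$, and let $\Gamma$ be its stabilizer, a subgroup of finite index in $H$. Let $W=\mathrm{Hom}(\Lambda,\RR)$, with the dual action of $H$. For non-zero $w\in W$, define
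$$
L_w=\bigoplus_{\lambda\in\Lambda}\Big(A_\lambda\cap\Big(Q+\sum_{w(\mu)<w(\lambda)}A_\mu\Big)\Big),
\qquad\mbox{and put}\qquad L=\bigcap_{w\neq0}L_w.
$$
Each $L_w$ is a graded ideal which contains $Q^*$ and depends only on the ray through $w$. By \eqref{conj}, ${}^gL_w=L_{gw}$ for $g\in\Gamma$. Thus $L$ is a graded $\Gamma$-stable ideal. We proceed in four steps. The first adapts Bergman's argument on logarithmic limit sets \cite{Ber}, and the next two adapt a compactness argument of Bieri and Strebel \cite{BieStr}.

\smallskip
{\em Step 1: $L_w\neq Q^*$ for all $w\neq0$.}
Let $\Delta$ consist of $0$ and of all $w\neq 0$ with $L_w=Q^*$. This set is $\Gamma$-stable. Since $Q\neq Q^*$, there is a non-zero $f\in Q$ none of whose non-zero components lies in $Q^*$. In particular $f$ is not homogeneous. If $w$ takes distinct values on the degrees occurring in $f$, then the component on whose degree $w$ is largest belongs to $L_w\setminus Q^*$. So $\Delta$ is contained in a finite union of rational hyperplanes of $W$.

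Finite unions of rational subspaces of $W$ are Zariski closed, so they satisfy the descending chain condition. They are also closed under finite intersections. Hence there is a smallest such union $Z$ containing $\Delta$. It is $\Gamma$-stable and different from $W$. The maximal subspaces contained in $Z$ are proper, rational and finite in number, and $\Gamma$ permutes them. The annihilator in $\Lambda\otimes\QQ$ of any one of them is therefore a non-zero subspace which is stable under a subgroup of finite index in $H$. As $\Lambda$ is a plinth, this annihilator is $\Lambda\otimes\QQ$. Hence $\Delta=Z=\{0\}$.

\smallskip
{\em Step 2: $L\neq Q^*$.}
Choose an inner product on $\Lambda\otimes\RR$, and let $\Sigma\subset W$ be the unit sphere of the dual norm. Let $w\in\Sigma$. The right ideal $L_w\cap B$ of $B$ is finitely generated, so there is a finite set $E_w\subset\Lambda$, on which $w$ is negative, such that
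\begin{equation}\label{reduce}
L_w\cap B\subseteq Q+\sum_{\mu\in E_w}A_\mu.
\end{equation}
Choose $\varepsilon_w>0$ so that the open set
$$
U_w=\{v\in\Sigma\mid v(\mu)<-\varepsilon_w\mbox{ for all }\mu\in E_w\}
$$
contains $w$. For $v\in U_w$, inclusion \eqref{reduce} gives $L_w\cap B\subseteq L_v$. Since the grading is strong, $L_w=(L_w\cap B)A\subseteq L_v$. By compactness, $\Sigma$ is covered by finitely many sets $U_{w_1},\dots,U_{w_k}$, and then
$$
L=L_{w_1}\cap\dots\cap L_{w_k}.
$$
Each $L_{w_j}$ properly contains the prime ideal $Q^*$, and hence so does $L$.

\smallskip
{\em Step 3: condition {\rm(a)} holds.}
Let $\varepsilon=\min_j\varepsilon_{w_j}$, let $D$ be an upper bound for the norms of the elements of all the $E_{w_j}$, and set $\rho_0=D^2/(2\varepsilon)$ and $J=L\cap B$. Take $\lambda\in\Lambda$ with $|\lambda|>\rho_0$. The functional $\langle\lambda,-\rangle/|\lambda|$ lies in some $U_{w_j}$. For all $\mu\in E_{w_j}$ we then have
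$$
|\lambda+\mu|^2\leq|\lambda|^2-2\varepsilon|\lambda|+D^2<|\lambda|^2.
$$
Multiplying \eqref{reduce}, for $w=w_j$, by $A_\lambda$ on the left, we obtain
\begin{equation}\label{shrink}
A_\lambda J\subseteq Q+\sum_{|\nu|<|\lambda|}A_\nu\qquad\mbox{whenever } |\lambda|>\rho_0.
\end{equation}
Let $T=A/Q$ and $\overline B=B/(Q\cap B)$, and let $T_\rho$ be the image of $\sum_{|\lambda|\leq\rho}A_\lambda$ in $T$. A ball contains finitely many points of $\Lambda$. So each $T_\rho$ is a finitely generated right $\overline B$-module, and by \eqref{shrink} the module $T/T_{\rho_0}$ is the union of an ascending sequence of submodules, starting at zero, whose successive factors are annihilated by $J$.

By Step 2, the $\Lambda$-stable ideal $J$ properly contains the $\Lambda$-prime ideal $Q^*\cap B=Q\cap B$. By \eqref{gprime} and (N2), its image in $\overline B$ contains a regular element. Therefore $T/T_{\rho_0}$ localizes to zero, and
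$$
T\otimes_{\overline B}\Frac\overline B\cong T_{\rho_0}\otimes_{\overline B}\Frac\overline B
$$
has finite length. If $Q'\supsetneq Q$, then Lemma~\ref{lem.rank} gives $Q'\cap B\supsetneq Q\cap B$, so $(Q')^*\supsetneq Q^*$.

\smallskip
{\em Step 4: condition {\rm(b)} holds.}
Let $Q\subsetneq Q'$ with $Q'\in Y$. Choose a non-zero homomorphism $w:\Lambda\to\ZZ$. It induces a $\ZZ$-grading of $A$, for which $Q'$ is graded and $L_w\subseteq\ini(Q)$. By (R2) and Lemma~\ref{lem.degen},
$$
L\subseteq\ini(Q)\prec\ini(Q')=Q'.
$$
So $Q'$ properly contains a prime which contains $L$, and hence it properly contains a prime $M$ minimal over $L$. Since $L$ is graded and $\Gamma$-stable, $M$ is graded and has finite $\Gamma$-orbit. Thus $M\in Y$, and $Q^*\subsetneq L\subseteq M\subsetneq Q'$ by Step 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.poly}]
(1) Let $I\subsetneq I'$ be $G$-prime ideals of $R$. The ring $\overline S=S/IS$ is strongly graded with identity component $R/I$. By \eqref{gprime} and (N2), $I'/I$ contains a regular element $c$ of $R/I$. If $cs=0$ with $s\in\overline S_g$, then $c$ annihilates $s\overline S_{g^{-1}}\subseteq R/I$. So $s\overline S_{g^{-1}}=0$, and $s=0$ because $1\in\overline S_{g^{-1}}\overline S_g$. Thus $c$ has zero right annihilator in $\overline S$, and (N3) gives $IS\prec I'S$. By \eqref{drop}, the function $I\mapsto\dim S/IS$ is strictly decreasing on $G$-primes. This proves $\dim_GR\leq\dim S$.

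For the upper bound, take $H$ and the series \eqref{plinth}. The ring $S$ is strongly $G/H$-graded and is a finitely generated right $S_H$-module. By Lemma~\ref{lem.rank}, the map $Q\mapsto Q\cap S_H$ is strictly increasing on $\Spec S$. By \eqref{gprime} and \eqref{drop}, the function $Q\mapsto\dim S_H/(Q\cap S_H)$ is strictly decreasing, so $\dim S\leq\dim S_H$. Now apply Lemma~\ref{lem.plinth} to the strongly $H$-graded ring $S_H$ and to each factor of \eqref{plinth}. Here $X(H)=\Spec S_H$. Since $H$ has finite index in $G$, the set $X(1)$ consists of the primes of $R$ with finite $G$-orbit. Therefore
$$
\dim S\leq\dim X(H)\leq\dim X(1)+p=\dim_GR+p(G).
$$

(2) In a group ring the action \eqref{action} on the ideals of $R$ is trivial, so (1) gives $\dim R[G]\leq\dim R+p$. For the reverse inequality, choose a prime $P$ of $R$ with $\rk P=\dim R$, and let $K_i$ be the kernel of the natural surjection $R[H]\to(R/P)[H/H_i]$. The group $H/H_i$ has a subnormal series with infinite cyclic factors. Hence $(R/P)[H/H_i]$ is an iterated skew Laurent extension of a prime ring, and it is prime. Thus $K_0\subsetneq\dots\subsetneq K_p$ is a chain of primes with $R[H]/K_p\cong R/P$, and $\dim R[H]\geq\dim R+p$. Finally, the lower bound in (1), applied to the grading of $R[G]$ by the finite group $G/H$, gives
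\[
\dim R[G]\geq\dim_{G/H}R[H]=\dim R[H]\geq\dim R+p. \qedhere
\]
\end{proof}

\appendix
\section{Incomparability in $\ZZ$-graded rings}
The following lemma needs no chain condition. It is known, and goes back to unpublished work of Bergman; see \cite{ChiQui} for extensions to other grading groups. A proof by a division argument is included to keep the paper self-contained.

\begin{lemma}\label{lem.inc}
Let $Q$ be a prime ideal of a $\ZZ$-graded ring $S$, and assume that $Q$ is not graded. Then $J^*\supsetneq Q^*$ for every ideal $J\supsetneq Q$.
\end{lemma}
\begin{proof}
After factoring out $Q^*$, we may assume that $S$ is prime, $Q\neq0$ and $Q^*=0$. Let $J\supseteq Q$ be an ideal with $J^*=0$. We must show that $J=Q$.

Say that an element has {\em type} $(e,d)$ if the degrees of its non-zero components lie in the interval $[e-d,e]$. The {\em width} of a non-zero element is the least $d$ for which it has some type $(e,d)$. Choose a non-zero $f\in J$ of least width $m$, and let $a$ be its top component. Then $m>0$ and $a\notin Q$. For homogeneous $s$, the top components of $fsa$ and $asf$ cancel in the difference $fsa-asf\in J$, which must vanish by the choice of $m$. Hence
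\begin{equation}\label{commute}
fsa=asf\qquad\mbox{for all } s\in S.
\end{equation}

Let $g\in J$ have type $(e,d)$ with $k=d-m+1\geq0$, and let $s_1,\dots,s_k$ be homogeneous. Put $e'=e+\sum_i\deg s_i+(k-1)\deg a$. We claim that
\begin{equation}\label{divide}
g\,s_1a\,s_2a\cdots s_ka=hf\qquad\mbox{for some $h$ of type $(e',d-m)$}.
\end{equation}
If $k=0$, then $g=0$ by the choice of $m$, and we take $h=0$. If $k>0$, let $g_e$ be the component of $g$ of degree $e$. The element $g'=gs_1a-g_es_1f$ lies in $J$ and has type $(e+\deg s_1+\deg a-1,\,d-1)$. By induction on $k$, $g's_2a\cdots s_ka=h'f$ with $h'$ of type $(e'-1,d-m-1)$. By \eqref{commute},
$$
g_es_1f\,s_2a\cdots s_ka=(g_es_1\,as_2\cdots as_k)f,
$$
and the factor in brackets is homogeneous of degree $e'$. Its sum with $h'$ is the required $h$.

Now take a non-zero $g\in Q$ of least width $d$, so that $d\geq m$. Since $S$ is prime, the $s_i$ can be chosen so that the left side of \eqref{divide} is non-zero. Then $hf$ is a non-zero element of $Q$. By \eqref{commute} and the primeness of $S$,
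$$
0\neq hfSa=haSf\subseteq Q.
$$
So $ha\neq0$. Its width is at most $d-m<d$, hence $ha\notin Q$. Since $Q$ is prime, $f\in Q$. For an arbitrary non-zero $g\in J$, formula \eqref{divide} now gives $g(Sa)^k\subseteq Sf\subseteq Q$ for some $k$. As $a\notin Q$, it follows that $g\in Q$. Therefore $J=Q$.
\end{proof}

\end{document}
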